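\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\Tr}{\mathfrak{T}}
\newcommand{\Rad}{\mathsf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
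\newcommand{\cS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Lb}{{\underline{L}}}

\title[Finite Energy Gauge Fields Which Do Not Scatter]{Failure of Asymptotic Completeness for Finite Energy Maxwell-Scalar and Yang--Mills Fields on Minkowski Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Maxwell-scalar field system and the Yang--Mills equations on $\R^{1+3}$ have global solutions of arbitrarily small energy which do not scatter. All but an arbitrarily small fraction of their energy falls behind every light cone and never reaches null infinity. For the Maxwell-scalar field system we also show that every finite energy solution has a radiation field, and that solutions of different energies can have the same one. Our method is to confine a neutral beam by an infinite sequence of charged shells of summable energy, and to justify this by a relative energy estimate in a conformal frame adapted to the shells. Although completeness fails, we prove for the Maxwell-scalar field system that it holds on a dense $G_\delta$ subset of the energy space.
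\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the late-time behaviour of finite energy solutions, on Minkowski space $(\R^{1+3},\eta)$, of the Maxwell-scalar field (or massless Maxwell--Klein--Gordon) system
\begin{equation}\label{MSF}\tag{MSF}
\nabla^bF_{ab}=\Im(\bar\phi\D_a\phi),\qquad \D^a\D_a\phi=0,\qquad F=\d A,\quad \D=\nabla+iA,
\end{equation}
and of the Yang--Mills equations with compact gauge group,
\begin{equation}\label{YM}\tag{YM}
\D^bF_{ab}=0,\qquad F_{ab}=\pa_aA_b-\pa_bA_a+[A_a,A_b],\quad \D=\nabla+[A,\cdot\,].
\end{equation}
Smooth solutions are global by the work of Eardley and Moncrief \cite{EM82}, and finite energy solutions by that of Klainerman and Machedon \cite{KM94,KM95} (see also \cite{ST10,KRT11,OT19}). The fields are massless and the equations conformally invariant. It is therefore natural to expect that all of the energy is carried to null infinity $\scri^+$, and that a solution can be recovered from what arrives there. These are the two properties on which a conformal scattering theory rests, and they underlie the programme begun by Baez \cite{Bae89}.

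The results in this direction which we know of all assume weighted norms. The conformal method \cite{CBC81,CBPS83,Tau19} extends solutions through $\scri^+$ by solving on the Einstein cylinder $\R\times\mathbb S^3$. Nicolas and Taujanskas \cite{NT25} recently brought this method down to finite energy on the cylinder for \eqref{MSF}. On Minkowski space that energy carries the weight $1+r^2$. Vector field methods allow a non-zero charge, and weights $r^\gamma$, $\gamma>1$, on the chargeless part of the data. They were developed for small data by Lindblad and Sterbenz \cite{LS06}, for large data by Yang and Yu \cite{Yan18,YY19}, and for chargeless Yang--Mills fields by Wei, Yang and Yu \cite{WYY24}. Solutions with prescribed weighted data on $\scri^+$ are constructed in \cite{He21,DMWY23}.

Without weights the problem is of a different kind. The energy is subcritical, so it controls small scales well and large scales badly (cf.\ the discussion in \cite{KT17}). For defocusing energy-subcritical scalar wave equations, Shen \cite{She18,She20} proved in various cases that finite energy solutions scatter outside every light cone. He isolated the remaining obstruction, a possible \emph{retarded energy} which drifts away from the light cone. To our knowledge, it was not known whether a gauge field in $3+1$ dimensions can lose energy in this way.

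The \textbf{main result} of this paper is that it can, and that \emph{both of the above expectations are false in the energy space}, even for small energy. For \eqref{MSF} we construct a continuum of solutions which share one radiation field and differ in the amount of energy they send to timelike infinity $i^+$ (Theorem~\ref{thm:main}). For \eqref{YM}, with any compact group whose Lie algebra is non-abelian, we construct solutions which send almost all of their energy to $i^+$ (Theorem~\ref{thm:YM}). The loss is visible in the energy density, so no choice of gauge or long-range phase correction can repair it. In the positive direction, we show that every finite energy solution of \eqref{MSF} has a radiation field and that the generic one scatters, with no assumption on size, charge or decay (Theorem~\ref{thm:rad}).

\section{Overview of the Method}

We keep a beam travelling along the $x^1$-axis at the width $t^{1/2}$ for all time. A wave confined in this way has speed $1-O(t^{-1})$, and lags behind the light cone by a distance of order $\log t$. A linear antecedent is Yafaev's observation that a slowly expanding potential well can destroy completeness for the Schr\"odinger equation \cite{Yaf78,Yaf79}. Here the well has to be produced by the solution itself, out of a finite amount of energy. There are five steps.

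\subsection{Step 1. A conformal frame} We foliate the forward light cone by light cones whose vertices run along a spacelike parabola, in coordinates of Newman--Unti type \cite{NU63}. After a rescaling, the metric near the beam is asymptotic to $\d\zeta\,\d s-|\d\xi|^2-\frac14|\xi|^2\d s^2$, where $s\approx\log t$. A wave of frequency $k$ in $\zeta$ then obeys a Schr\"odinger equation with the repulsive potential $-k^2|\xi|^2$, which expresses diffraction.

\subsection{Step 2. The lens} A thin charged shell crossing the axis changes the phase of a passing wave. By Gauss's law this phase depends only on the charge density of the shell, whereas the energy of the shell is its amount of charge times its frequency. Shells of decreasing frequency therefore give strong kicks at a summable cost. We arrange them in opposite pairs, as in alternating gradient focusing \cite{CLS52}. The net effect is the potential $+|\xi|^2$, for either sign of charge.

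\subsection{Step 3. The beam} We may thus take the beam to be real, so that to leading order it carries no current. For $|k|<1$ it lies in the ground state of the oscillator with potential $(1-k^2)|\xi|^2$.

\subsection{Step 4. Backward stability} We compare exact solutions with this ansatz by a relative energy in the spirit of Dafermos \cite{Daf79}. We use a null multiplier $N$, the gauge $A(N)=0$, and a weight similar to Alinhac's ghost weight \cite{Ali01}. With these choices the large components of the lens do not appear in the estimate.

\subsection{Step 5. Passage to the limit} We solve backwards from later and later times and extract a weak limit, as in Merle's construction \cite{Mer90}. Counting energy then identifies the radiation field of the limit.

\section{Notation}

We use the conventions of \cite{NT25} for the equations, with signature $(+,-,-,-)$. We write $x=r\omega$, $u=t-r$, $L=\pa_t+\pa_r$ and $\Lb=\pa_t-\pa_r$. The level sets of $u$ are $C_u$. A subscript $\omega$ denotes components in an orthonormal frame of the \emph{unit} sphere. The electric and magnetic fields are $\bE_i=F_{0i}$ and $\mathbf B$. From Section~\ref{sec:frame} to Section~\ref{sec:YM}, the symbols $\nabla$ (without an index) and $\Delta$ act in a variable $\xi\in\R^2$, and the constants in $\la$ and $O(\cdot)$ do not depend on the parameters $n$, $n_0$, $n_1$, $T$ and $c$ introduced there.

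\section{Finite Energy Solutions}

\subsection{Energy at timelike infinity}
For a metric $h$, a 2-form $f$ and a complex 1-form $\pi$, put
\[
\bT[f]_{ab}=-\langle f_{ac},f_b{}^c\rangle+\tfrac14h_{ab}\langle f_{cd},f^{cd}\rangle,\qquad
\bT[\pi]_{ab}=\Re(\bar\pi_a\pi_b)-\tfrac12h_{ab}\bar\pi_c\pi^c .
\]
These tensors satisfy the dominant energy condition whether or not $f$ and $\pi$ solve any equation. The stress-energy tensor is $\bT[F]+\bT[\D\phi]$ for \eqref{MSF} and $\bT[F]$ for \eqref{YM}. The conserved energy is $\En=\int\bT_{00}\,\d x$. The energy inside a forward light cone is non-decreasing in $t$, so the following limits exist.

\begin{definition}
The \emph{energy at timelike infinity} is
\[ \En_{i^+}=\lim_{U\to\infty}\ \lim_{t\to\infty}\int_{r\le t-U}\bT_{00}\,\d x . \]
\end{definition}

It vanishes for finite energy free waves, and hence for any solution whose energy density approaches that of a free wave in $L^1$. For smooth solutions of \eqref{MSF} we shall also use the flux bound
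\begin{equation}\label{flux}
\int_{C_u\cap\{t\ge0\}}\big(|F_{L\omega}|^2+r^2\bE_r^2+r^2\mathbf B_r^2+r^2|\D_L\phi|^2+|\D_\omega\phi|^2\big)\,\d r\,\d\omega\le2\En^{\rm ext}(u),
\end{equation}
where $\En^{\rm ext}(u)\le\En$ is the energy of the data in $\{r>-u\}$.

\subsection{The energy space}

\begin{definition}
The energy space $\cH$ of \eqref{MSF} consists of the data $d=(\mathbf a,\bE_0,\phi_0,\phi_1)$ for $(\mathbf A,\bE,\phi,\D_t\phi)$ on $\R^3$ such that
\[ \mathbf a\in\dot H^1,\quad \phi_0\in L^6,\quad \bE_0,\ \phi_1,\ \mathbf D\phi_0\in L^2,\qquad \operatorname{div}\bE_0=-\Im(\bar\phi_0\phi_1). \]
These five norms make $\cH$ a complete metric space. We write $\cD\subset\cH$ for the smooth compactly supported data.
\end{definition}

If $\operatorname{div}\mathbf a=0$, the energy controls all five norms, by the diamagnetic and Sobolev inequalities.

\subsection{Well-posedness}
We rely on two known results.

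\begin{theorem}[Klainerman--Machedon \cite{KM94}; Keel--Roy--Tao {\cite[\S\S1, 3]{KRT11}}]\label{thm:KRT}
Let $\sigma>\sqrt3/2$. In Coulomb gauge, \eqref{MSF} is globally well-posed for $(\mathbf A,\phi)\in H^\sigma$, $\pa_t(\mathbf A,\phi)\in H^{\sigma-1}$. The solution, together with $A_0\in\dot H^1$, depends continuously on the data, and smoothness persists.
\end{theorem}

\begin{theorem}[Klainerman--Machedon \cite{KM95}; Tao \cite{Tao03}; Oh--Tataru \cite{OT19}]\label{thm:OT}
Finite energy data for \eqref{YM} in $H^1_{\rm loc}\times L^2_{\rm loc}$ have a global solution in temporal gauge, with conserved energy and finite speed of propagation. It is smooth if the data are, and in general it is locally a limit of smooth solutions in the energy norm. On sets of bounded energy it depends continuously on the data in $H^\sigma_{\rm loc}\times H^{\sigma-1}_{\rm loc}$, $\frac34<\sigma<1$.
\end{theorem}

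The next lemma follows from Theorem~\ref{thm:KRT} by a localization of the data, which we carry out in the Appendix.

\begin{lemma}\label{lem:flow}
\textup{(i)} $\cD$ is dense in $\cH$. The solution map of \eqref{MSF} in the temporal gauge $A_t=0$ extends continuously from $\cD$ to $\cH$, with $(F,\D\phi)\in C^0(\R;L^2)$ and $(A,\phi)\in C^0(\R;L^2_{\rm loc})$.

\textup{(ii)} A bounded sequence in $\cH$ has a subsequence along which $(A,\phi)$ converges in $L^2_{\rm loc}(\R^{1+3})$ to the solution with some data $d\in\cH$. The energy of $d$ is at most the lower limit of the energies.
\end{lemma}

\section{Main Results}

Let $(A,\phi)$ be the temporal gauge solution with data $d\in\cH$. For $u_0\in\R$ put $r_0=\max(-u_0,1)$ and
\[ \lambda_{u_0}(r,\omega)=\int_{r_0}^{r}A_r(u_0+r',r'\omega)\,\d r'\quad(r\ge r_0),\qquad \lambda_{u_0}=0\quad (r<r_0). \]
Since $\pa_tA_r=\bE_r$, this is well defined and depends continuously on $d$ in $L^2_{\rm loc}$. The gauge transformation $\phi\mapsto\e^{i\lambda_{u_0}}\phi$ keeps $A_t=0$ and sets $A_L=0$ on $C_{u_0}\cap\{r\ge r_0\}$. Define
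\[ \Rad_{u_0}(t)(u,\omega)=\tfrac12\big(\e^{i\lambda_{u_0}}r\D_\Lb\phi,\ F_{\Lb\omega}\big)\big|_{r=t-u}, \]
extended by zero to $u>t$. Then $\En$ is the sum of $\|\Rad_{u_0}(t)\|^2_{L^2(\R\times\mathbb S^2)}$ and the non-negative contributions of the components in \eqref{flux}. We call two such pairs in $L^2(\R\times\mathbb S^2)$ \emph{equivalent} if they differ only by a factor $\e^{i\lambda(\omega)}$ in the first entry. This is the residual gauge freedom.

\begin{theorem}\label{thm:rad}
For every $d\in\cH$ the \emph{radiation field} $\Tr(d)=\lim_{t\to\infty}\Rad_0(t)$ exists as a weak limit in $L^2(\R\times\mathbb S^2)$, and
\begin{equation}\label{balance}
\|\Tr(d)\|^2+\En_{i^+}(d)\le\En(d).
\end{equation}
The data with $\|\Tr(d)\|^2=\En(d)$ form a dense $G_\delta$ subset of $\cH$. For such data there are a free Maxwell field $F^{\rm lin}$ and a free wave $\phi^{\rm lin}$ such that
\[ \|F-F^{\rm lin}\|_{L^2(\R^3)}+\|\e^{i\lambda_0}\D\phi-\d\phi^{\rm lin}\|_{L^2(\R^3)}\to0\qquad\text{as }t\to\infty. \]
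\end{theorem}

\begin{theorem}\label{thm:main}
Let $m_0,\delta>0$. There is $\Rad_*\in L^2(\R\times\mathbb S^2)$ with $\|\Rad_*\|^2<\delta$ and the following property. For every $m\in[0,m_0]$ there are data $d_m\in\cH$ such that $\Tr(d_m)$ is equivalent to $\Rad_*$ and
\[ \En_{i^+}(d_m)=m,\qquad \En(d_m)=\|\Rad_*\|^2+m . \]
\end{theorem}

\begin{theorem}\label{thm:YM}
Suppose that the Lie algebra of the compact gauge group is non-abelian, and let $m,\delta>0$. Then \eqref{YM} has a global finite energy solution with $m\le\En_{i^+}\le\En\le m+\delta$.
\end{theorem}

Thus, on any neighbourhood of zero in $\cH$, the trace operator $\Tr$ is neither energy preserving nor injective modulo gauge. In particular, uniqueness fails for the Goursat problem from $\scri^+$ in the finite energy class.

\begin{remark}
The data in Theorems~\ref{thm:main} and \ref{thm:YM} are obtained by compactness, and we claim nothing about their smoothness or decay beyond finiteness of the energy. In particular we do not claim the additional condition $\phi_0\in L^2$ of \cite{KM94,NT25}, which the energy does not control. We leave open the least weight which restores completeness, and the analogues for \eqref{YM} of Theorem~\ref{thm:rad} and of non-injectivity.
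\end{remark}

\section{The Radiation Field}

\begin{lemma}\label{lem:weak}
Let $d\in\cH$, $U\ge1$ and $u_0<-U$, and let $G$ be smooth and supported in $\{|u|<U\}$. For $t_2\ge t_1\ge4|u_0|$,
\[ |\langle\Rad_{u_0}(t_2)-\Rad_{u_0}(t_1),G\rangle|\le CU\|G\|_{L^\infty}\big(\En\,\En^{\rm ext}(u_0)\big)^{1/2}+C_1t_1^{-1/3}. \]
Here $C$ is absolute, and $C_1$ depends only on $G$, $u_0$ and upper bounds for $\En$ and $\|\mathbf a\|_{\dot H^1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flow}(i) we may take $d\in\cD$. In a suitable gauge the rescaled solution then extends smoothly to the Einstein cylinder \cite{CBPS83,Tau19}, so $|\phi|=O(1/r)$ on each $C_u$. We work in the gauge given by $\lambda_{u_0}$. Let $\|\cdot\|$ be the norm of $L^2(\d r\,\d u\,\d\omega)$ on $\{|u|<U,\ r>t_1/2\}$. The five quantities in \eqref{flux} have norm $\la(U\En)^{1/2}$.

On $C_{u_0}$ we have $L\phi=\D_L\phi$ and $LA_\omega=F_{L\omega}$. Hardy's inequalities and \eqref{flux} therefore bound $\phi$ and $r^{-1}(A_\omega-A_\omega|_{r=r_0})$ in $L^2(C_{u_0},\d r\,\d\omega)$ by $C\En^{\rm ext}(u_0)^{1/2}$. The trace $A_\omega|_{r=r_0}$ is bounded in $L^2(\mathbb S^2)$ by $C_1$. We pass to the other cones at fixed $r$, using $\pa_t\phi=\D_t\phi$ and $\pa_tA_\omega=F_{t\omega}$. By conservation of energy,
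\[ \int_{u_0<u<U,\ r>t_1/2}\big(|\D_t\phi|^2+|\D_r\phi|^2+r^{-2}|F_{t\omega}|^2\big)\,\d r\,\d u\,\d\omega\la\En/t_1 . \]
Hence
\begin{equation}\label{small}
\|\phi\|+\|r^{-1}A_\omega\|\le C\big(U\En^{\rm ext}(u_0)\big)^{1/2}+C_1t_1^{-1/2}.
\end{equation}
Also $A_L=\int_{u_0}^u\bE_r\,\d u'$, so $\|rA_L\|\le C_1$. The field equations give
\begin{align*}
L\big(\D_\Lb(r\phi)\big)&=-iA_L\D_\Lb(r\phi)+r^{-1}\D_\omega\!\cdot\D_\omega\phi-ir\bE_r\phi,\\
L(F_{\Lb\omega})&=\nabla_\omega\bE_r\pm\nabla_\omega^\perp\mathbf B_r-\Im(\bar\phi\D_\omega\phi),
\end{align*}
with a sign depending on the orientation. Pair these with $G$, integrate over $t_1<t<t_2$, and integrate by parts once on the sphere. The terms in which $G$ is differentiated are at most $C_1t_1^{-1/2}$ by \eqref{flux}. So is the term with $A_L$. The others are bounded by
\[ C\|G\|_{L^\infty}\big(\|\D_\omega\phi\|+\|r\bE_r\|\big)\big(\|\phi\|+\|r^{-1}A_\omega\|\big), \]
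to which we apply \eqref{small}. Finally, $\D_\Lb(r\phi)-r\D_\Lb\phi=-\phi$, and $|\langle\phi(t),G\rangle|\le C_1t^{-1/3}$ because $\|\phi(t)\|_{L^6}^2\la\En$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
\emph{Existence.} For large $r$ we have $\pa_r(\lambda_{u_1}-\lambda_{u_0})=\int_{u_0}^{u_1}\bE_r\,\d u$. By \eqref{flux} this is integrable in $r$ for almost every $\omega$. So changing $u_0$ multiplies the first entry of $\Rad$ by a phase which converges as $r\to\infty$, and whose limit can be absorbed in the test function.

Let $G$ be bounded and supported in $\{|u|<U\}$. Approximate it in $L^2$ by smooth functions with the same bound. Lemma~\ref{lem:weak} shows that the oscillation of $\langle\Rad_0(t),G\rangle$ at $t=\infty$ is $\la U\|G\|_{L^\infty}(\En\,\En^{\rm ext}(u_0))^{1/2}$ for every $u_0<-U$. Letting $u_0\to-\infty$ gives weak convergence. The squared norm of $\Tr(d)$ on $\{u<U\}$ is at most the limit of the energy in $\{r>t-U\}$, which gives \eqref{balance}.

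\emph{Lower semicontinuity of $\|\Tr\|$.} Fix $d$ and $\delta>0$. Choose $U$ and a bounded $G$, supported in $\{|u|<U\}$, with $\|G\|_{L^2}\le1$ and $|\langle\Tr(d),G\rangle|>\|\Tr(d)\|-\delta$. Next choose $u_0$ so that the first term in Lemma~\ref{lem:weak} is less than $\delta$. Absorb the phase in $G$ and smooth it, keeping these properties. Then choose $t_1$ so that the second term is less than $\delta$. Both bounds persist for $d'$ near $d$, and $\Rad_{u_0}(t_1)$ is continuous in the data. Hence $\|\Tr(d')\|>\|\Tr(d)\|-6\delta$ for $d'$ near $d$.

\emph{Genericity.} The function $\En-\|\Tr\|^2$ is non-negative and upper semicontinuous, so its zero set is a $G_\delta$. This set contains the dense set $\cD$. Indeed, for $d\in\cD$, smoothness on the cylinder shows that $\Rad_0(t)$ converges locally uniformly. The conserved conformal energy shows that $u\Rad_0(t)$ is bounded in $L^2$ and that the other components of the energy tend to zero.

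If $\|\Tr(d)\|^2=\En(d)$, then $\Rad_0(t)$ converges strongly and the other components tend to zero in $L^2(\R^3)$. Finite energy free fields have the same behaviour, and they realize every radiation field in $L^2$ \cite{Fri80,LP67}. This proves the last claim.
\end{proof}

\section{A Conformal Frame for the Forward Light Cone}\label{sec:frame}

Let $x^\pm=t\pm x^1$, $y=(x^2,x^3)$ and $\cC=\{t>r\}$. For $\tau,\varrho>0$ and $\xi\in\R^2$ set
\[ x^-=\varrho-\sqrt\tau,\qquad x^+=\tau+\varrho|\xi|^2,\qquad y=\varrho\,\xi . \]
For fixed $\tau$ this parametrizes the forward light cone of the point $(x^-,x^+,y)=(-\sqrt\tau,\tau,0)$, less one generator. Put
\[ s=\log\tau,\quad \eps=\tau^{-1/2},\quad p=1-\tfrac12\eps|\xi|^2,\quad z=\frac1{p\varrho},\quad \zeta=\sqrt\tau-\tau z, \]
and let $K_s$ be the corresponding solid cone. We only use the range $p\ge\frac12$, with $s$ large.

\begin{lemma}\label{lem:frame}
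\textup{(i)} The metric $h=z^2\eta$ has zero scalar curvature, and
\[ h=\d\zeta\,\d s-p^{-2}|\d\xi|^2-b\,\d s^2,\qquad b=\tfrac12\eps\zeta^2+(1-\eps\zeta)\frac{|\xi|^2}{4p}. \]

\textup{(ii)} $(s,\zeta,\xi)$ are global coordinates on $\cC=\{|\xi|^2/2p<\zeta<\sqrt\tau,\ p>\frac12\}$, and $K_S\cap\cC=\{s\ge S\}$.

\textup{(iii)} The set $\{z=0\}$ is part of $\scri^+$. Near it, $(s,z,\xi)$ and $(u,1/r,\omega)$ are smoothly related. On it, $\xi$ is a stereographic coordinate for $\omega$, and
\[ u=\frac{\tau-\sqrt\tau|\xi|^2}{1+|\xi|^2},\qquad prz=\frac{1+|\xi|^2}2 . \]
\end{lemma}

\begin{proof}
Substitution in $\eta=\d x^+\d x^--|\d y|^2$ gives
\begin{align*}
\eta&=p\,\d\varrho\,\d\tau-\tfrac12\eps\,\d\tau^2-\eps\varrho\,\xi\cdot\d\xi\,\d\tau-\varrho^2|\d\xi|^2,\\
z^2\eta&=-\d z\,\d\tau-p^{-2}|\d\xi|^2-\big(\tfrac12\eps z^2+\eps^3z|\xi|^2/4p\big)\d\tau^2 .
\end{align*}
The formula for $h$ follows from $z=\eps(1-\eps\zeta)$. Consequently
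\begin{equation}\label{box}
\Box_h=4\pa_s\pa_\zeta+4\pa_\zeta b\,\pa_\zeta-\eps p^{-1}|\xi|^2\pa_\zeta-p^2\Delta ,
\end{equation}
where the second term is in divergence form. One checks that $\Box_h(1/z)=0$. Since $1/z$ is the rescaling of the constant solution on Minkowski space, the scalar curvature vanishes.

For (ii), $\sqrt\tau$ solves $R^2+|y|^2/(x^-+R)=x^+$. In $\cC$ the left side is convex in $R\ge0$ and is less than $x^+$ at $R=0$. So there is exactly one positive root, it is simple, and the point lies in $K_S$ exactly when $\e^{S/2}$ does not exceed it. The description of $\cC$ and part (iii) follow from
\[ u(t+r)=x^+x^--|y|^2=\sqrt\tau\,\big(\varrho(\sqrt\tau-|\xi|^2)-\tau\big),\qquad 2t=\varrho(1+|\xi|^2)+\tau-\sqrt\tau . \qedhere\]
\end{proof}

By conformal invariance, $(A,\phi)$ solves \eqref{MSF} for $\eta$ if and only if $(A,\hat\phi)$, with $\hat\phi=\phi/z$, solves the same equations for $h$. We use the frame
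\[ N=\pa_\zeta,\qquad M=\pa_s+b\,\pa_\zeta,\qquad p\,\pa_{\xi^1},\quad p\,\pa_{\xi^2}, \]
and write $\perp$ for components along the last two vectors. The vectors $N$ and $M$ are future null, the volume form is $\frac12p^{-2}\d s\,\d\zeta\,\d\xi$, and
\begin{equation}\label{inner}
X^aY_a=2X_NY_M+2X_MY_N-X_\perp\cdot Y_\perp .
\end{equation}
For $Q=\bT[f]+\bT[\pi]$, formed with $h$, we find
\begin{equation}\label{PN}
P_N^2:=Q_{NN}=|f_{N\perp}|^2+|\pi_N|^2,\qquad P_M^2:=Q_{NM}=|f_{NM}|^2+\tfrac14|f_{\perp\perp}|^2+\tfrac14|\pi_\perp|^2,
\end{equation}
and $|Q_{N\perp}|\la P_NP_M$. Here $f_{\perp\perp}$ is the single transverse component of $f$.

From $p\,\d\tau=\d x^++|\xi|^2\d x^--2\xi\cdot\d y$ we obtain $\pa_ts=(1+|\xi|^2)/p\tau$. Let $\Lambda=1+|\zeta|+|\xi|$. Where $\eps|\zeta|\le\frac12$, differentiating the definitions gives $\pa_t=N+O(\eps\Lambda^4)$ in our frame. The flux of Minkowskian energy through a subset $\Sigma$ of $\pa K_s$ in this region is therefore
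\begin{equation}\label{coneflux}
\int_\Sigma Q(N,\pa_t)\,p^{-2}\d\zeta\,\d\xi=\int_\Sigma\Big(P_N^2+O(\eps\Lambda^4)(P_N^2+P_M^2)\Big)\d\zeta\,\d\xi ,
\end{equation}
where $Q$ is formed from $f=F$ and $\pi=\D\hat\phi+\hat\phi\,\d\log z$. Note that $N\log z=O(\eps)$ there and that $\nabla z=0$. Finally, the set
\[ \Sigma_s=\pa K_s\cap\{s\le\zeta\le5s,\ |\xi|^2\le s\} \]
lies in $\cC$, and on it
\begin{equation}\label{late}
u=\zeta-\tfrac12|\xi|^2+o(1)\ge s/3\qquad(s\to\infty).
\end{equation}

\section{The Approximate Solution}\label{sec:approx}

Fix a large integer $n_0$. Put $s_0=64\log n_0$, $\Omega=\cC\cap\{s>s_0\}$ and $I_n=[64\log n,64\log(n+1)]$ for $n\ge n_0$. We always let $n$ denote the index with $s\in I_n$. Thus $\tau\approx n^{64}$, $\eps\approx n^{-32}$ and $|I_n|\approx n^{-1}$. The exponents below are not optimized.

\subsection{The lens}
Let $H$ be a smooth function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\sqrt{H'}$ smooth. On $I_n$ put
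\[ \theta(s)=nH\big(n^{58}(s-s_n')\big)-nH\big(n^{58}(s-s_n'')\big). \]
Here $s_n'$ is the midpoint of $I_n$, and $s_n''$ is chosen so that $\int_{I_n}\theta^2=|I_n|$. Then $s_n''-s_n'\approx n^{-3}$, and
\begin{equation}\label{theta}
\int_{I_n}\theta\,\d s\la n^{-2},\qquad \vartheta(s):=\int_{s_0}^s(\theta^2-1)\,\d s'=O(n^{-1}).
\end{equation}
We call the two intervals of length $n^{-58}$ on which $\theta$ varies the \emph{pulses}.

Choose real radial $V_\pm\in C_c^\infty(\R^2)$ with disjoint supports and equal $L^2$ norms, such that $V_+^2=2$ on the unit disc. Then $\Delta V=V_+^2-V_-^2$ has a compactly supported radial solution, and $\nabla V=\xi$ on the unit disc. With $\nu=n^{60}$, and $\iota=\pm1$ the sign of $\theta'$ on the pulse, define
\begin{gather*}
\Theta=\theta(s)(\log n)^2\,V(\xi/\log n),\qquad \chi=\pa_s\Theta,\\
\psi=|\theta'|^{1/2}\sum_\pm V_\pm(\xi/\log n)\,(\nu\pm\iota\chi)^{-1/2}\,\e^{\pm i\iota\nu s}.
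\end{gather*}
The function $\chi$ and its $\xi$-derivatives are $O(n^{59}\log^2n)$, which is much smaller than $\nu$. So $\psi$ is smooth, $\psi$ and its $\xi$-derivatives are $O(1)$, and $|\pa_s\psi|\la\nu$. As $V_\pm$ have disjoint supports,
\begin{equation}\label{gauss}
\Im\big(\bar\psi(\pa_s+i\chi)\psi\big)=\Delta\chi,\qquad \Im(\bar\psi\nabla\psi)=0 .
\end{equation}

The \emph{lens} is the configuration with potential $\chi\,\d s$ and rescaled scalar field $p\psi$. Its curvature $\cF=\d\chi\wedge\d s$ satisfies $\cF(N,\cdot)=0$ and $\nabla^b\cF_{ab}\,\d x^a=p^2\Delta\chi\,\d s$. By \eqref{gauss}, \emph{the lens satisfies the Maxwell equations exactly}. Since $\d s$ is null and dual to $2N$, and nothing in the lens depends on $\zeta$, its error in the scalar equation is just $-p^2\Delta(p\psi)$.

The lens is smooth up to $z=0$. Let $\Rad_*$ be its radiation field, that is, the boundary value of $(\D_t(rzp\psi),\cF_{t\omega})$ with the first entry parallel transported along the generators of $\scri^+$. We extend it by zero to the rest of $\scri^+$. By Lemma~\ref{lem:frame}(iii),
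\begin{equation}\label{lensenergy}
\fe:=\|\Rad_*\|^2=\int\frac{1+|\xi|^2}{p\tau}\big(|(\pa_s+i\chi)\psi|^2+|\nabla\chi|^2\big)\d s\,\d\xi\la\sum_{n\ge n_0}n^{-64+120-58}\log^4n .
\end{equation}
Thus $\fe\to0$ as $n_0\to\infty$. The Minkowskian energy of each pulse at time $t$ tends, as $t\to\infty$, to its contribution to $\fe$.

\subsection{The beam}
We take $j=1$ for \eqref{MSF}. The case $j=2$ is used in Section~\ref{sec:YM}. Fix a non-zero $\gamma\in C_c^\infty((\frac12,\frac34))$. For $0\le c\le1$ put $\kappa=\sqrt{1-k^2}$, $Z=\kappa-i\vartheta(s)/2k$ and
\[ \beta_0=c\,\Re\int\gamma(k)\exp\Big(ik\zeta+\frac{ij\kappa s}{2k}-\frac Z2|\xi|^2\Big)\d k,\qquad \beta=\beta_0\,\chi_0(\eps\zeta)\,\chi_0(\eps|\xi|^2). \]
Here $\chi_0\in C_c^\infty((-\frac12,\frac12))$ equals $1$ on $[-\frac14,\frac14]$. The \emph{beam} is $\boldsymbol\beta=\beta$ if $j=1$, and $\boldsymbol\beta=\beta\,\xi^\perp$ with $\xi^\perp=(-\xi^2,\xi^1)$ if $j=2$. By Plancherel's theorem,
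\[ \fm:=\int|\pa_\zeta\beta_0|^2|\xi|^{2j-2}\,\d\zeta\,\d\xi=c^2\fm_1, \]
where $\fm_1>0$ depends only on $\gamma$ and $j$. Define the envelope
\[ \fb=\e^{-|\xi|^2/4}\big(1+\operatorname{dist}(\zeta,[s,5s])\big)^{-10}. \]

\begin{lemma}\label{lem:beam}
The beam and its $(\zeta,\xi)$-derivatives, multiplied by any fixed polynomial in $\xi$, are $O(c\fb)$. Moreover,
\[ (\Box_h+p^2|\nabla\Theta|^2)\boldsymbol\beta=O(n^{-1}\fb) \]
componentwise. The integrals of $|\pa_\zeta\boldsymbol\beta|^2\d\zeta\,\d\xi$ over $\pa K_s$ and over $\Sigma_s$ both tend to $\fm$ as $s\to\infty$.
\end{lemma}

\begin{proof}
On the support of $\gamma$ we have $\kappa/2>0.33$. The $k$-derivative of the phase $k\zeta+j\kappa s/2k$ is $\zeta-js/(2k^2\kappa)$, and $1.3<j/(2k^2\kappa)<4.7$. Hence the $(\zeta,\xi)$-derivatives of $\beta_0$ are $O(c\,\e^{-0.3|\xi|^2})$. For $\zeta\notin[s,5s]$, integration by parts in $k$ gains any power of $(s+|\zeta|)^{-1}$. This proves the first and last claims.

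Let $\Box_0=4\pa_s\pa_\zeta+|\xi|^2\pa_\zeta^2-\Delta$. Apply $\Box_0+\theta^2|\xi|^2$ to the exponential in $\beta_0$, multiplied by $\xi^\perp$ if $j=2$. The effect is multiplication by
\[ -2j\kappa-(\theta^2-1)|\xi|^2-k^2|\xi|^2+2jZ-Z^2|\xi|^2+\theta^2|\xi|^2=2j(Z-\kappa)+(\kappa^2-Z^2)|\xi|^2 . \]
This is $O(n^{-1}(1+|\xi|^2))$ by \eqref{theta}. The remaining errors are smaller. By \eqref{box}, the coefficients of $\Box_h-\Box_0$ are $O(\eps\Lambda^4)$. We have $\nabla\Theta=\theta\xi$ for $|\xi|\le\log n$, and $|\nabla\Theta|\la\theta|\xi|$ everywhere. So $p^2|\nabla\Theta|^2-\theta^2|\xi|^2$ contributes $O(n^2(\eps+\e^{-(\log n)^2/100})\fb)$. The cutoffs vary only where $\beta_0$ and its derivatives are smaller than $\fb$ by any power of $\eps$.
\end{proof}

\subsection{The errors}
The approximate solution of \eqref{MSF} on $(\Omega,h)$ is
\[ \cA=\chi\,\d s,\qquad \Phi=p\psi+\e^{-i\Theta}\beta,\qquad \cF=\d\cA,\qquad \Pi_a=(\nabla_a+i\cA_a)\Phi . \]
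Its errors are $\fr=(\nabla^a+i\cA^a)\Pi_a$ and $\fj_a=\nabla^b\cF_{ab}-\Im(\bar\Phi\Pi_a)$. Put
\[ \mu_N=|\Pi_N|+|\cF_{N\perp}|,\qquad \mu_\perp=|\Pi_\perp|+|\cF_{NM}|+|\cF_{\perp\perp}| . \]
Let $\mathbf 1$ be the indicator function of the set where $s$ lies in a pulse and $|\xi|\le C\log n$, with $C$ so large that this set contains the support of the lens.

\begin{lemma}
In $\Omega$ we have
\begin{equation}\label{errors}
\begin{gathered}
\mu_N\la c\fb,\qquad \mu_\perp\la c(1+\theta)\fb+\mathbf 1,\qquad |\fj_N|\la\mathbf 1\,\fb,\\
|\fr|+|\fj_\perp|\la(n^{-1}+\theta)\fb+\mathbf 1\,(1+n^{40}\fb).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Conjugation by $\e^{-i\Theta}$ replaces $\cA$ with $\cA-\d\Theta=-\nabla\Theta\cdot\d\xi$. Therefore
\[ \fr=-p^2\Delta(p\psi)+\e^{-i\Theta}\big((\Box_h+p^2|\nabla\Theta|^2)\beta+ip^2(2\nabla\Theta\cdot\nabla\beta+\beta\Delta\Theta)\big). \]
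Next, $\Pi_N=\e^{-i\Theta}\pa_\zeta\beta$ and $\Pi_\perp=p\nabla(p\psi)+p\,\e^{-i\Theta}(\nabla\beta-i\beta\nabla\Theta)$. Also $\fj_N=-\Im(\bar\Phi\Pi_N)$ and $\fj_\perp=-\Im(\bar\Phi\Pi_\perp)$. As $\beta$ is real, outside the pulses $\fj_N=0$ and $\fj_\perp=p\beta^2\nabla\Theta$. Now use Lemma~\ref{lem:beam}, $|\nabla^2\Theta|\la\theta$ and $\theta\le n$.
\end{proof}

The factor $n^{40}$ is generous. It is there so that \eqref{errors} also covers \eqref{YM}.

\section{Backward Stability}\label{sec:stab}

For $S>s_0$ and $T>0$ let $\Omega_{S,T}=\Omega\cap\{s<S,\ t<T\}$. Let $(A,\hat\phi)$ be a smooth solution on the closure of $\Omega_{S,T}$, in the gauge $A_N=0$. Put
\[ a=A-\cA,\quad w=\hat\phi-\Phi,\quad f=F-\cF,\quad \pi=\D\hat\phi-\Pi,\quad Q=\bT[f]+\bT[\pi], \]
and define $P_N$ and $P_M$ by \eqref{PN}. Since $A_N=\cA_N=0$,
\begin{equation}\label{transport}
\pa_\zeta w=\pi_N,\qquad \pa_\zeta a_\perp=f_{N\perp},\qquad \pa_\zeta a_M=f_{NM}.
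\end{equation}

\subsection{The relative energy}

\begin{lemma}
We have the pointwise bound
\begin{equation}\label{divQ}
|N^b\nabla^aQ_{ab}|\la(|a_\perp|+|w|)(\mu_\perp P_N+\mu_NP_M)+\mu_N|a_M|P_N+(|\fr|+|\fj_\perp|)P_N+|\fj_N|P_M .
\end{equation}
\end{lemma}

\begin{proof}
With $\D$ the exact connection, the differences satisfy
\begin{gather*}
\nabla^bf_{ab}=\Im(\bar{\hat\phi}\pi_a+\bar w\Pi_a)-\fj_a,\qquad \d f=0,\qquad \D^a\pi_a=-\fr-ia^a\Pi_a,\\
\D_a\pi_b-\D_b\pi_a=if_{ab}\hat\phi+i\cF_{ab}w-i(a_a\Pi_b-a_b\Pi_a).
\end{gather*}
Moreover,
\[ \nabla^aQ_{ab}=f_b{}^c\nabla^af_{ca}+\Re\big(\overline{\D^a\pi_a}\,\pi_b+\bar\pi^a(\D_a\pi_b-\D_b\pi_a)\big). \]
The two terms containing $\hat\phi$ are $f_{bc}\Im(\bar{\hat\phi}\pi^c)$ and $f_{ab}\Im(\bar{\hat\phi}\pi^a)$, and they cancel. Using $a_N=0$ and $\cF(N,\cdot)=0$, we are left with
\[ N^b\nabla^aQ_{ab}=f_{Nc}\big(\Im(\bar w\Pi^c)-\fj^c\big)-\Re\big(\overline{(\fr+ia^a\Pi_a)}\,\pi_N+i\bar\pi^aa_a\Pi_N\big). \]
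Expanding the contractions by \eqref{inner} gives \eqref{divQ}.
\end{proof}

The right side of \eqref{divQ} has no terms which are cubic in the differences. It also does not involve $\Pi_M$ or $\cF_{M\perp}$, which are of size up to $n^{60}$.

\subsection{The weight}
Let $W(x)=\e^{x/1000}$ for $x\le0$ and $W(x)=(1+x/2500)^{5/2}$ for $x\ge0$. Put
\[ g=\e^{s/64}\,W(\zeta-5s),\qquad \ell=g/\pa_\zeta g=1000+\tfrac25(\zeta-5s)_+ . \]
In $\Omega$ we have $0<\zeta\la n^{32}$, and so
\begin{equation}\label{gsize}
\ell\la n^{32},\qquad g\la n^{81},\qquad \ell^{3/2}\fb\la1,\qquad \int g\ell\,\fb^2\,\d\zeta\,\d\xi\la n .
\end{equation}

\begin{lemma}\label{lem:weight}
For $n_0$ large, $Mg-g\,\pa_\zeta b\ge g/100$ in $\Omega$. If $v$ vanishes at the right endpoint of a $\zeta$-interval, then on that interval
\begin{equation}\label{hardy}
\int g\ell^{-l-1}|v|^2\,\d\zeta\le100\int g\ell^{1-l}|\pa_\zeta v|^2\,\d\zeta,\qquad l=1,2 .
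\end{equation}
\end{lemma}

\begin{proof}
Since $b\ge\frac12\eps\zeta^2$ and $\pa_\zeta b\le\eps\zeta$,
\[ g^{-1}Mg-\pa_\zeta b\ge\frac1{64}-\frac5{1000}+\eps\zeta\Big(\frac\zeta{2\ell}-1\Big). \]
The last term is non-negative if $\zeta\ge5s\ge2000$. Otherwise it is at least $-5s\eps=o(1)$. For \eqref{hardy}, note that $\pa_\zeta(g\ell^{-l})\ge\frac15g\ell^{-l-1}$. Integrate by parts, discard the boundary term at the left endpoint, which has a favourable sign, and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The estimate}
Integrating over the level sets of $s$ in $\Omega_{S,T}$, define
\[ X(s)=\int gP_N^2\,p^{-2}\d\zeta\,\d\xi,\qquad Y(s)=\int g\ell^{-1}P_M^2\,p^{-2}\d\zeta\,\d\xi . \]
Thus $X$ is the flux of the current $gQ_{ab}N^b$. Let $X_*$ be the total flux of this current through the parts $\{s=S\}$ and $\{t=T\}$ of the boundary.

\begin{lemma}\label{lem:stab}
There is $c_0>0$, independent of $n_0$, $S$ and $T$, such that if $c\le c_0$, and $a$ and $w$ vanish on $\{t=T\}$, then
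\[ \int_{s_0}^S(X+Y)\,\d s\la1+X_* . \]
\end{lemma}

\begin{proof}
We have $\mathcal L_Nh=-(\pa_\zeta b)\,\d s^2$, and the gradient of $g$ is $2(Mg)N+2(Ng)M$. Hence
\[ \nabla^a(gQ_{ab}N^b)=2(Mg-g\,\pa_\zeta b)P_N^2+2g\ell^{-1}P_M^2+gN^b\nabla^aQ_{ab}. \]
Integrate over the part of $\Omega_{S,T}$ to the future of a level set of $s$. The flux through the past null boundary $\pa\cC$ is non-negative by the dominant energy condition, and we discard it. Every $\zeta$-line in $\Omega_{S,T}$ ends on $\{t=T\}$. So by \eqref{transport} and \eqref{hardy},
\begin{equation}\label{potentials}
\int g\ell^{-2}(|a_\perp|^2+|w|^2)\,\d\zeta\,\d\xi\la X,\qquad \int g\ell^{-3}|a_M|^2\,\d\zeta\,\d\xi\la Y .
\end{equation}
With \eqref{divQ} and Lemma~\ref{lem:weight}, this gives
\[ X(s)+\int_s^S\Big(\frac X{100}+Y\Big)\le X_*+C\int_s^S\Big(\alpha_1X+\alpha_2\sqrt{XY}+\rho_1\sqrt X+\rho_2\sqrt Y\Big), \]
where, on each level set of $s$,
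\[ \alpha_1=\sup\ell\mu_\perp,\quad \alpha_2=\sup\ell^{3/2}\mu_N,\quad \rho_1^2=\int g(|\fr|^2+|\fj_\perp|^2),\quad \rho_2^2=\int g\ell|\fj_N|^2 . \]
By \eqref{theta}, \eqref{errors} and \eqref{gsize}, we have $\alpha_2\la c$ and $\alpha_1\la c+\alpha_3$, where
\begin{gather*}
\int_{I_n}\alpha_3\la n^{-2}+n^{32-58},\qquad \int_{I_n}\rho_2^2\la n^{1-58},\\
\int_{I_n}\rho_1\la n^{1/2}n^{-2}+n^{-58}\big(n^{(81+32)/2}\log n+n^{41}\big)\la n^{-3/2}\log n .
\end{gather*}
All three bounds are summable in $n$. For $c_0$ small, Young's inequality allows us to absorb the terms with a factor $c$, and the factor $\sqrt Y$, in the left side. What remains on the right is at most $X_*+C+C\int_s^S(\alpha_3+\rho_1)X$. Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Solution on Minkowski Space}\label{sec:global}

We now prove Theorem~\ref{thm:main}. Fix $c\in[0,c_0]$.

\subsection{Finitely many pulses}\label{sec:finite}
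Let $n_1>n_0$ and $S=64\log n_1$. Near $s=S$ the approximate solution is $(0,\beta)$. Choose $T\ge n_1$ so large that:
\begin{itemize}
\item the support of $\beta$ for $s_0\le s\le S$ lies in $\{t<T\}$;
\item on $\{t=T\}$, the pulses with $n<n_1$ have compact support in $\cC\setminus K_S$;
\item their total energy at time $T$ is within $1/n_1$ of its limit.
\end{itemize}

The real function $z\beta$ on $\pa K_S$ is smooth and compactly supported away from the vertex. By the linear Goursat theorem \cite{Hor90}, it is the trace of a real free wave in $K_S$. The data of this wave on the ball $K_S\cap\{t=T\}$ lie in $H^1_0\times L^2$, and the map from such data to the trace is an isometry from energy to flux. By \eqref{coneflux} and Lemma~\ref{lem:beam}, the energy is $\fm+o(1)$ as $n_1\to\infty$. Approximate these data by real $C_c^\infty$ data in the ball. We obtain a smooth free wave $\phi^{\rm lin}$, of energy $\fm+o(1)$, such that
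\begin{equation}\label{final}
\int_{\pa K_S\cap\cC\cap\{t<T\}}g\,|\pa_\zeta(\phi^{\rm lin}/z-\beta)|^2\,p^{-2}\d\zeta\,\d\xi\le1 .
\end{equation}

On $\{t=T\}$ take the sum of the Cauchy data of $(0,\phi^{\rm lin})$ and of the pulses $(\chi\,\d s,zp\psi)$ with $n<n_1$. The supports are disjoint. The first summand satisfies the constraint because $\phi^{\rm lin}$ is real, and the second because the lens satisfies the Maxwell equations. So these data launch a smooth global solution, whose energy is $\fe+\fm+o(1)$. By finite speed of propagation it equals $(0,\phi^{\rm lin})$ in $K_S\cap\{t\le T\}$.

In $\Omega_{S,T}$, pass to the gauge $A_N=0$ by the transformation which is the identity on $\{t=T\}$. Since $N$ is transversal to this hypersurface, $a$, $w$, $f$ and $\pi$ all vanish on it. Since $N$ is tangent to $\pa K_S$, the transformation is also the identity there. Hence $X_*\le1$ by \eqref{final}, and Lemma~\ref{lem:stab} applies uniformly in $n_1$.

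\subsection{The limit}\label{sec:limit}
Put the data at $t=0$ in Coulomb gauge, so that they are bounded in $\cH$. By Lemma~\ref{lem:flow}(ii), as $n_1\to\infty$ along a subsequence, the temporal gauge solutions converge in $L^2_{\rm loc}$ to the solution with some data $d\in\cH$. Moreover,
\begin{equation}\label{upper}
\En(d)\le\fe+\fm .
\end{equation}
By \eqref{potentials}, the potentials in the gauge $A_N=0$ are bounded in $L^2_{\rm loc}(\Omega)$. The functions relating the two gauges are therefore bounded in $H^1_{\rm loc}(\Omega)$, modulo $2\pi\mathbb Z$. We may assume that they converge, weakly and almost everywhere, to some $\lambda\in H^1_{\rm loc}(\Omega)$.

Form the differences $a$, $w$, $f$, $\pi$ from $(A',\phi')=(A+\d\lambda,\e^{-i\lambda}\phi)$. Weak lower semicontinuity gives
\begin{gather}
\int_\Omega g\big(P_N^2+\ell^{-1}P_M^2+\ell^{-2}|w|^2\big)\,\d s\,\d\zeta\,\d\xi<\infty,\label{lim1}\\
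\int_{\Omega\cap\{s<S',\ z<z_0\}}\big(|a|^2+|w|^2\big)\,\d s\,\d\zeta\,\d\xi\le C(S')\,z_0^2\qquad\text{for all }S',\ z_0 .\label{lim2}
\end{gather}
Here $|a|^2=|a_\perp|^2+|a_M|^2$. To obtain \eqref{lim2}, integrate \eqref{transport} from $\{t=T\}$ before taking the limit.

\subsection{The beam does not reach null infinity}\label{sec:lost}
On $\Sigma_s$ we have $\ell=1000$ and $g\ge\e^{s/100}$. By \eqref{lim1} there is a sequence $s\to\infty$, which can be chosen to avoid any given null set, along which $P_N$, $P_M$ and $w$ tend to zero in $L^2(\Sigma_s)$. By \eqref{coneflux}, \eqref{errors} and Lemma~\ref{lem:beam}, the energy flux of the solution through $\Sigma_s$ tends to $\fm$ along this sequence.

By \eqref{late}, $\Sigma_s$ is part of the null past boundary of $K_s\cap\{u\ge s/3\}$. The energy identity in this region shows that, for large $t$, the energy in $\{r\le t-s/3\}$ is at least the flux through $\Sigma_s$. This holds for smooth solutions, and hence by approximation for our solution and almost every $s$. Therefore
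\begin{equation}\label{lower}
\En_{i^+}(d)\ge\fm .
\end{equation}

\subsection{The radiation field is that of the lens}
Let $\cS=\{z=0,\ s>s_0,\ p>\frac12\}$, which contains the support of $\Rad_*$. By Lemma~\ref{lem:frame}(iii), $\cS$ meets every generator of $\scri^+$ but one in a half-line containing $\{u>\e^{s_0}\}$. Near $\cS$ we have $\beta=0$.

Write $r=Rr'$ with $r'\in[1,2]$, and let $R\to\infty$. By \eqref{lim2}, the fields $A'_t$, $A'_\omega$ and $r\phi'$ converge in $L^2_{\rm loc}([1,2]\times\cS)$ to the boundary values of the lens. Hence $\D_t(r\phi')$ and $F_{t\omega}$ converge to those of the lens as distributions. They are bounded in $L^2_{\rm loc}$ by the energy, so they converge weakly. By \eqref{flux}, they differ from $\frac12r\D_\Lb\phi'$ and $\frac12F_{\Lb\omega}$ by terms which tend to zero in $L^2_{\rm loc}$.

It remains to compare the gauges. Take $u_1>\e^{s_0}$ and put $\lambda'=\lambda+\lambda_{u_1}$, so that $\e^{i\lambda_{u_1}}\phi=\e^{i\lambda'}\phi'$. Then $\pa_t\lambda'=A'_t$, and for almost every $u_1$ we have $L\lambda'=A'_L$ on $C_{u_1}$. The vector field $r^2L$ is smooth up to $\cS$. So \eqref{lim2} gives $\int^\infty|A'_L|\,\d r<\infty$ on almost every outgoing ray. For almost every $u_1$, it follows that $\lambda'|_{C_{u_1}}$ has a limit $\lambda_\infty(\omega)$ for almost every $\omega$. Then
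\[ \lambda'\to\lambda_\infty(\omega)+\int_{u_1}^u\cA_t|_{z=0}\,\d u' \]
locally in measure on $[1,2]\times\cS$. Testing against products of a function of $r'$ and a function on $\cS$, we conclude that $\Tr(d)$ is equivalent to $\Rad_*$ on $\cS$.

Combining this with \eqref{lower}, \eqref{balance} and \eqref{upper} gives
\[ \fe+\fm\le\|\Tr(d)\|^2+\En_{i^+}(d)\le\En(d)\le\fe+\fm . \]
So equality holds throughout. Thus $\Tr(d)$ vanishes outside $\cS$, $\En_{i^+}(d)=c^2\fm_1$, and $\En(d)=\fe+c^2\fm_1$. The lens does not depend on $c\in[0,c_0]$.

Finally, apply the dilation which multiplies all energies by $m_0/(c_0^2\fm_1)$. This factor is independent of $n_0$. By \eqref{lensenergy}, we can therefore choose $n_0$ so that the rescaled value of $\fe$ is less than $\delta$. Theorem~\ref{thm:main} is proved. \qed

\section{The Yang--Mills Equations}\label{sec:YM}

We now prove Theorem~\ref{thm:YM}. A compact non-abelian Lie algebra contains $\mathfrak{su}(2)$, so it suffices to treat that case. Write $\mathfrak{su}(2)=\mathbb C\oplus\R e_3$, with $[e_3,v]=iv$ and $[v,v']=\Im(\bar vv')e_3$ for $v,v'\in\mathbb C$. The $\mathbb C$-valued part of the potential takes the place of the scalar field.

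Let $\cA$ be a potential with $\cA_\zeta=0$, curvature $\cF$ and covariant derivative $\mathscr D$, and put $\fj_a=\mathscr D^b\cF_{ab}$. In the coordinates $(s,\zeta,\xi^i)$, summing over repeated $i,l\in\{1,2\}$,
\begin{equation}\label{YMcomp}
\begin{aligned}
\fj^s&=4\pa_\zeta\cF_{\zeta s}-2p^2\mathscr D_i\cF_{\zeta i},\\
p^{-2}\fj^i&=4\mathscr D_s\cF_{\zeta i}+4\pa_\zeta(b\cF_{\zeta i})-2\mathscr D_i\cF_{\zeta s}+\mathscr D_l(p^2\cF_{il}),\\
-p^{-2}\fj^\zeta&=4\mathscr D_s(p^{-2}\cF_{\zeta s})+\mathscr D_i(2\cF_{si}+4b\cF_{\zeta i}).
\end{aligned}
\end{equation}
The Bianchi identity has been used in the second line. Note that $\fj^s=2\fj_N$.

\subsection{The lens}
With $\chi$ and $\psi$ as before, and a complex function $q(s,\xi)$ to be chosen, put
\[ \cA^{\rm lens}=\chi e_3\,\d s+\psi\,\d\xi^1+(\zeta-\sqrt\tau)\,p^2q\,\d s . \]
Then $\cF_{\zeta i}=0$, $\cF_{\zeta s}=p^2q$ and $\fj_N=0$. On $z=0$, the $e_3$-component of $\fj^\zeta$ vanishes by \eqref{gauss}, and what remains is
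\begin{equation}\label{YMconstraint}
-\tfrac12p^{-2}\fj^\zeta=(\pa_s+i\chi)(2q+\pa_1\psi)+2i\psi\,\pa_1\chi .
\end{equation}
On the amplitude of $\e^{\pm i\iota\nu s}$, the operator $\pa_s+i\chi$ acts as $i(\chi\pm\iota\nu)+\pa_s$. Each $s$-derivative of the amplitudes costs $n^{58}$, whereas $|\chi\pm\iota\nu|\approx n^{60}$. Also $\psi\,\pa_1\chi=O(\nu)$. A finite Neumann series therefore gives a smooth $q$, supported in $\operatorname{supp}\psi$, such that \eqref{YMconstraint} is $O(n^{-200})$, and such that $q$ and its $\xi$-derivatives are $O(1)$. The limiting energy of this lens is again given by \eqref{lensenergy}.

\subsection{The beam}
Take $j=2$ and
\[ \cA=\cA^{\rm lens}+\e^{-i\Theta}\boldsymbol\beta\cdot\d\xi,\qquad \boldsymbol\beta=\beta\,\xi^\perp . \]
Since $\beta$ and $\Theta$ are radial, $\e^{-i\Theta}\boldsymbol\beta$ is divergence free in $\xi$. Its components and their $\zeta$-derivatives commute with each other. Outside the pulses, \eqref{YMcomp} therefore gives $\fj_N=0$ and
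\[ p^{-2}\fj^i=\e^{-i\Theta}(\Box_h+p^2|\nabla\Theta|^2)\boldsymbol\beta_i+O\big((n^{-1}+\theta)\fb\big). \]
In the pulses, $\pa_s\Theta$ cancels against $\chi$ in $\mathscr D_s\cF_{\zeta i}$. The additional terms in $\fj^i$ which involve only the lens are $O(1)$. The mixed terms are $O(n^{32}\fb)$, the largest being the bracket of $(\zeta-\sqrt\tau)p^2q$ with $\cF_{\zeta i}$. The only term in $\fj_N$ is a multiple of $[\psi,\cF_{\zeta1}]$. Thus \eqref{errors} holds, with $\Pi$ and $\fr$ omitted.

\subsection{Stability}
For an exact solution with $A_N=0$, put $a=A-\cA$, $f=F-\cF$ and $Q=\bT[f]$. Then \eqref{transport} holds for $a$, and
\[ \D^bf_{ab}=-\fj_a-[a^b,\cF_{ab}],\qquad \D_{[a}f_{bc]}=-[a_{[a},\cF_{bc]}]. \]
Moreover,
\[ N^b\nabla^aQ_{ab}=\langle f_N{}^c,\D^af_{ca}\rangle+\tfrac32N^b\langle f^{ac},\D_{[b}f_{ac]}\rangle . \]
Since $a_N=0$, the brackets contribute only products of the types
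\[ f_{N\perp}a_M\cF_{N\perp},\quad f_{N\perp}a_\perp\cF_{NM},\quad f_{N\perp}a_\perp\cF_{\perp\perp},\quad f_{NM}a_\perp\cF_{N\perp},\quad f_{\perp\perp}a_\perp\cF_{N\perp}. \]
So \eqref{divQ} holds, and with it Lemma~\ref{lem:stab}.

\subsection{The final data}
We follow Section~\ref{sec:finite}. Solve the scalar Goursat problem on $\pa K_S$ for each of the two components of $\boldsymbol\beta/\varrho$. By uniqueness and symmetry under $\mathrm O(2)$, the solution is an axisymmetric multiple of $y^\perp$. We keep this form when smoothing its data. As a 1-form in $\d y$ it is then divergence free, so it is a Maxwell potential, which we regard as taking values in $\R\subset\mathbb C$. Before smoothing, its pullback to $\pa K_S$ is $\boldsymbol\beta\cdot\d\xi$. Its energy is the sum of the two scalar energies, which is $\fm+o(1)$. As before we arrange $X(S)\le1$.

The lens now satisfies the constraint on $\{t=T\}$ only up to the error $z^2\fj(\pa_t)$. We have $\fj_N=0$, and $\pa_t\xi\to0$ at $\scri^+$. Hence, as $T\to\infty$ with $n_1$ fixed,
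\[ \fj(\pa_t)=O(n^{-200})\,\pa_ts+o(1) \]
on the pulses. We remove the error by adding $vr^{-2}\pa_r$ to $\bE$. The covariant divergence of this field is $r^{-2}\D_rv$, so $v$ is found by integrating radially outwards from $v=0$. For large $T$ the ball $K_S\cap\{t=T\}$ contains the origin, so $v$ vanishes in it. In $\Omega\cap\{s<S\}$, $s$ decreases outwards, and so $|v|\la n^{-200}+o(1)$. The corrected data are smooth, and the energy of the correction tends to zero as $T\to\infty$.

On $\{t=T\}$ we still have $a=0$, but now $f=-v\,\d u\wedge\d(1/r)$. As $T\to\infty$, this part of the boundary converges in $C^1$ to a part of $\{z=0\}$, whose null generator is $M$. There $f_{\perp\perp}=0$ and $|f_{NM}|\la|v|$, by Lemma~\ref{lem:frame}(iii). Since $g\la n^{81}$ and $|\xi|^2\la n^{32}$, the flux is $\la\sum_nn^{81+32-400}+o(1)$. So $X_*\la1$ for $T$ large, and Lemma~\ref{lem:stab} applies uniformly in $n_1$.

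\subsection{The limit}
The data at $t=0$ have bounded energy. By Uhlenbeck's compactness theorem \cite{Uhl82}, after gauge transformations a subsequence converges weakly in $H^1_{\rm loc}\times L^2_{\rm loc}$. It converges strongly in $H^\sigma_{\rm loc}\times H^{\sigma-1}_{\rm loc}$ for $\sigma<1$. By Theorem~\ref{thm:OT}, the solutions converge in $L^2_{\rm loc}$ to a finite energy solution with $\En\le\fe+\fm$.

The $\mathrm{SU}(2)$-valued transformations to the gauge $A_N=0$ are bounded in $H^1_{\rm loc}(\Omega)$. So \eqref{lim1} follows as in Section~\ref{sec:limit}, and Section~\ref{sec:lost} gives $\En_{i^+}\ge\fm$. Take $c=c_0$, dilate so that $\fm$ becomes $m$, and choose $n_0$ large. This proves Theorem~\ref{thm:YM}. \qed

\section{Appendix}

\subsection{Localization of data}
Let $\chi_1\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Let $k_1\in C_c^\infty(\{4<|x|<5\})$ be real with $\int k_1^2=1$. Put $\chi_R=\chi_1(\cdot/R)$ and $k_R=k_1(\cdot/R)$. Let $\mathcal B_R$ be Bogovski\u{\i}'s right inverse of the divergence on $B_{6R}$ \cite{Bog79}. It maps mean-zero functions in $L^l$ to $W_0^{1,l}$ for $1<l<\infty$, preserves $C_c^\infty$, and has norm $O(R)$ on $L^2$.

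For $d\in\cH$ put $q=\int\nabla\chi_R\cdot\bE_0$, and define $d^R$ by
\begin{gather*}
\mathbf a^R=\chi_{2R}\mathbf a,\qquad \phi_0^R=\chi_R\phi_0+R^{-3/4}k_R,\qquad \phi_1^R=\chi_{2R}\phi_1-iqR^{-9/4}k_R,\\
\bE_0^R=\chi_R\bE_0+\mathcal B_R\big(qR^{-3}k_R^2-\nabla\chi_R\cdot\bE_0\big).
\end{gather*}
These data satisfy the constraint, have compact support, and agree with $d$ on $B_R$. The map $d\mapsto d^R$ is affine, and is bounded and continuous into $H^1\times L^2\times H^1\times L^2$. As $R\to\infty$, we have $\|\nabla\chi_R\cdot\bE_0\|_{L^2}=o(R^{-1})$ and $q=o(R^{1/2})$. It follows that $d^R\to d$ in $\cH$.

\subsection{Proof of Lemma~\ref{lem:flow}}
Mollify $d^R$. The error in the constraint tends to zero in $L^{3/2}$. We make its mean vanish by adding a small multiple of $i\phi_0$ to $\phi_1$, and then remove it with $\mathcal B_R$. This proves that $\cD$ is dense.

Let $d_l\in\cD$ converge to $d$. Then $d_l^R\to d^R$. This remains true after the transformation to Coulomb gauge, whose gauge function converges in $H^2_{\rm loc}$. Apply Theorem~\ref{thm:KRT} with $\sigma=1$, and return to temporal gauge by means of $\int A_0\,\d t$. By finite speed of propagation for smooth solutions, we obtain convergence in the domain of dependence of $B_R$. The energy outside this domain is bounded by that of the data outside $B_R$, which is uniformly small for large $R$. This proves (i).

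A bounded sequence $d_l$ in $\cH$ has a weakly convergent subsequence. By Rellich's theorem, $\mathbf D\phi_0$ and the constraint pass to the limit. So the limit $d$ lies in $\cH$, and its energy is at most the lower limit of the energies. For each $R$, the Coulomb gauge representatives of $d_l^R$ converge strongly in $H^\sigma\times H^{\sigma-1}$ for $\sqrt3/2<\sigma<1$. Theorem~\ref{thm:KRT} now gives (ii) in the same way. \qed

\end{document}
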